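\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\poly}{Poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem*{introcor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

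\title{Homotopy rigidity of connectedness loci in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The connectedness locus of degree $d$ polynomials is a nested intersection of balls, and for $d=2$ it is expected to be contractible. We prove that it is not contractible for any $d\ge3$. In fact its Shilov boundary, which is the closure of the Misiurewicz polynomials, cannot be moved at all: the inclusion of this set in the connectedness locus is homotopic to no other map. The same rigidity holds in the domain and in the target of every primitive straightening map with a single cycle of small Julia sets. Hence, of the four types of primitive small copies in the cubic connectedness locus, only the product of two Mandelbrot sets can be contractible.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Mandelbrot set $\cM$ is usually pictured as a pinched disk. If it is locally connected, as Douady and Hubbard conjectured, then it is contractible, and in particular its tips can be pulled in along its veins. In degree $d\ge3$ the role of $\cM$ is played by the connectedness locus $\cC(d)\subset\C^{d-1}$. Branner and Hubbard \cite{BH} for $d=3$, and Lavaurs \cite{La} in general, proved that $\cC(d)$ is cellular, that is, a nested intersection of balls. It can therefore be shrunk to a point inside any of its neighborhoods. Inou and Kiwi \cite{IK} described small copies inside $\cC(d)$ by means of straightening maps. Their work and that of Shen and Wang \cite{SW} shows that the primitive copies are compact and connected, and correspond bijectively to their models. These results leave open a basic question about the global topology. Can $\cC(d)$, or one of its small copies, be shrunk to a point inside itself?

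\medskip
We summarize our answer here. Precise statements are in Section~\ref{sec-outline}.

Our first goal is to show that $\cC(d)$ is not contractible when $d\ge3$, and that the obstruction is present along its whole Shilov boundary. No homotopy of $\cC(d)$ which starts at the identity can move a Misiurewicz polynomial, even for a short time. Thus the homotopy type of $\cC(d)$ retains the Shilov boundary as a topological space, although its \v{C}ech cohomology is that of a point.

Our second goal is to prove the same for straightening maps. We treat both the small copy and its model, provided that the renormalization is primitive and has one cycle of small Julia sets. For cubic polynomials this covers the adjacent, bitransitive and capture types. The remaining type gives copies of $\cM\times\cM$.

The mechanism is that of the double comb. A comb whose teeth accumulate on a segment is contractible, but the points of that segment must begin by moving towards the spine. If a point is a limit of teeth of two combs whose spines lie in opposite directions, it cannot move. We find parabolic polynomials which are limits of three families of ``teeth'' in $\cC(d)$. Along a homotopy each family forbids the difference of the Fatou coordinates of two critical points to cross a certain line, and the three lines bound a triangle. Such traps accumulate at every Misiurewicz polynomial.

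\medskip
Two critical points in one parabolic basin are a classical source of irregular behavior. Douady and Hubbard \cite{DH2} used them to show that straightening can be discontinuous, and Inou \cite{In} showed that this is the rule. Lavaurs \cite{La} proved that $\cC(3)$ is not locally connected. Local connectivity also fails for the real cubic locus \cite{EY}, for the closure of the model capture component \cite{Mi2}, and for the model capture locus \cite{Wa}. The multicorns, which are antiholomorphic analogues of $\cM$, are not path connected \cite{HS}. We take from this literature the idea of studying parameter space through the intersection of two translates of a Julia set in a Fatou coordinate (see also \cite{IM}), and the idea that isolated pieces of such an intersection give teeth. Failure of local connectivity does not prevent contractibility, as the comb shows. The new points are the construction of three families of teeth that block each other, and the proof that all three accumulate at one and the same polynomial.

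We do not decide whether $\cC(d)$ is path connected, and we do not treat small copies with several cycles of small Julia sets.

\section{Outline of results}
\label{sec-outline}

In this section we fix the loci under consideration and state Theorems~\ref{thm-rigid} and~\ref{thm-contractible}. Throughout the paper $d\ge3$. Numbered references to \cite{IK} are to its arXiv version.

\subsection{Models and small copies}
Let $\poly(d)$ be the space of monic centered polynomials of degree $d$, and let $\cC(d)$ consist of those with connected Julia set.

A \emph{reduced mapping schema} $T$ is a finite set $|T|$ together with a self-map and a degree function $\delta\ge2$. Its \emph{total degree} is $1+\sum_v(\delta(v)-1)$. The space $\poly(T)$ consists of the maps of $|T|\times\C$ which cover the self-map of $|T|$ and restrict on the fiber over $v$ to a monic centered polynomial of degree $\delta(v)$. Those with bounded critical orbits form the compact set $\cC(T)$. We call $T$ \emph{connected} if its self-map has only one periodic cycle. A schema with one vertex gives $\cC(d)$. The cubic capture schema gives
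\[
\mathcal{MK}=\{(c,z);\ c\in\cM,\ z\in K(z^2+c)\}.
\]

Let $f_0\in\cC(d)$ be hyperbolic and post-critically finite, with rational lamination $\lambda_0$. The associated \emph{small copy} $\cC(\lambda_0)$ consists of the maps in $\cC(d)$ whose rational lamination contains $\lambda_0$. The first return map of $f_0$ to its critical points defines a schema $T$ of total degree $d$, which is connected exactly when $f_0$ has one attracting cycle in $\C$. We say that $f_0$ is \emph{primitive} if its bounded Fatou components have disjoint closures. In that case straightening is a bijection $\cC(\lambda_0)\to\cC(T)$, by \cite{IK,SW}.

\medskip
\emph{From now on $X$ denotes one of the following loci:}
\begin{itemize}
\item $X=\cC(T)$, where $T$ is a connected reduced schema of total degree $d$;
\item $X=\cC(\lambda_0)$, where $f_0$ is primitive and has one attracting cycle in $\C$.
\end{itemize}
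The main example is $X=\cC(d)$.

\subsection{Rigidity}
A map is \emph{Misiurewicz} if all its critical points are strictly preperiodic. Let $S(X)$ be the closure of the set of Misiurewicz maps in $X$. By Dujardin and Favre \cite{DF}, $S(\cC(d))$ is both the Shilov boundary of $\cC(d)$ and the support of the bifurcation measure. We only use the definition.

\begin{introtheorem}[Homotopy rigidity]
\label{thm-rigid}
Let $N$ be a relatively open subset of $S(X)$. Let $H:N\times[0,1]\to X$ be continuous, with $H(f,0)=f$ for all $f\in N$. Then $H(f,t)=f$ for all $f\in N$ and all $t\in[0,1]$.
\end{introtheorem}

In particular, every self-map of $X$ homotopic to the identity fixes $S(X)$ pointwise.

\subsection{Homotopy type}

\begin{introtheorem}
\label{thm-contractible}
The following statements hold.
\begin{enumerate}
\item $X$ is not contractible. Moreover, no neighborhood in $X$ of a point of $S(X)$ can be contracted to a point within $X$.
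\item Every homotopy equivalence from $X$ to a topological space restricts to an embedding of $S(X)$.
\item $\cC(d)$ is not homotopy equivalent to any CW complex.
\end{enumerate}
\end{introtheorem}

A hyperbolic cubic polynomial with connected Julia set has one attracting cycle unless it is of disjoint type. Together with \cite[Theorem~E]{IK}, this gives a dichotomy.

\begin{introcor}
Let $f_0$ be a primitive hyperbolic post-critically finite cubic polynomial. Either $\cC(\lambda_0)$ is homeomorphic to $\cM\times\cM$, or neither $\cC(\lambda_0)$ nor its model $\cC(T)$ is contractible.
\end{introcor}

In Section~\ref{sec-anchored} we approximate Misiurewicz maps by parabolic maps of a special kind. Section~\ref{sec-implosion} describes the dynamics near such a map. The trap is built in Section~\ref{sec-trap} and filled with Misiurewicz maps in Section~\ref{sec-fill}. Both theorems are proved in Section~\ref{sec-proofs}.

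\section{Anchored maps}
\label{sec-anchored}

Here we put the two kinds of loci on a common footing and introduce the maps near which the traps will be found.

\subsection{Polynomial-like families}
Let $\Lambda\cong\C^{d-1}$ be the ambient space $\poly(T)$ or $\poly(d)$ of $X$. We use the following description of $X$.

\begin{quote}
Each $f\in X$ has a neighborhood in $\Lambda$ which parametrizes an analytic family $(h_g)$ of polynomial-like maps over $T$. On each fiber $h_g$ is a restriction of an iterate of $g$, and the critical points of $h_g$ are those of $g$. A parameter $g$ in this neighborhood belongs to $X$ if and only if all its critical points lie in the filled Julia set $K(h_g)$.
\end{quote}

For $X=\cC(T)$, restrict $g$ to large disks. For $X=\cC(\lambda_0)$, this is the content of the first two lemmas of \cite[Section~5.4]{IK}, whose hypotheses are verified at every $f\in X$ in the proof of \cite[Theorem~8.1]{IK}.

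Orbits, preimages and multipliers will refer to $h_g$. Note that $\{(g,z);\ z\in K(h_g)\}$ is closed. We often label the critical points $\omega_1,\dots,\omega_{d-1}$, with multiplicity. Maps with labeled critical points are again parametrized by $\C^{d-1}$, which is a finite branched covering of $\Lambda$.

\subsection{Critical relations}
Suppose that $h_f^{k_j}(\omega_j)$ is a periodic point $p_j$ whose multiplier is not $1$. Then $p_j$ continues holomorphically, and we put
\[
v_j(g)=h_g^{k_j}(\omega_j)-p_j(g).
\]

\begin{lem}
\label{lem-finite}
Let $f\in X$ be a labeled map at which $v_2,\dots,v_{d-1}$ are defined. Let $v_1$ be either a function of the same kind for $\omega_1$, or $\mu(g)-\mu(f)$, where $\mu$ is the multiplier of a cycle and $\mu(f)\neq1$ is a root of unity. Then $f$ is an isolated zero of $(v_1,\dots,v_{d-1})$.
\end{lem}

\begin{proof}
The nearby zeros lie in the affine algebraic set of labeled maps $g$ which satisfy the same preperiodicity relations as $f$. In the second case we also mark a periodic point of the prescribed period and multiplier. Every map in this set has bounded critical orbits. This is clear in the first case. In the second, the parabolic cycle attracts a critical point with infinite orbit, which can only be $\omega_1$. Since connectedness loci are compact, the algebraic set is compact, hence finite.
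\end{proof}

\begin{defn}
A map $f\in X$ is \emph{anchored} if it has a periodic point $\alpha$ whose multiplier is a root of unity of order divisible by $10$, and if $d-2$ of its $d-1$ critical points are eventually mapped to $\alpha$.
\end{defn}

The remaining critical point is then simple and attracted by the cycle of $\alpha$. The number $10$ will supply an irrational cross-ratio in Section~\ref{sec-trap}.

\begin{prop}
\label{prop-dense}
Every Misiurewicz map $f\in X$ is a limit of anchored maps.
\end{prop}

\begin{proof}
The argument is of a standard type (compare \cite{Mc}). Label the critical points so that $\omega_1$ lies in a periodic fiber. Since $T$ is connected, we may choose $p_1,\dots,p_{d-1}$ in this fiber. They are repelling. By Lemma~\ref{lem-finite} there is a holomorphic disk $s\mapsto g_s$, with $g_0=f$, on which $v_2=\dots=v_{d-1}=0$ and $v_1\not\equiv0$.

The point $\omega_1$ lies in the Julia set, so it has an iterated preimage $b$ close to $p_1$. After replacing $s$ by a power of $s$, this preimage continues holomorphically. Pulling it back by the inverse branch that fixes $p_1$, we get holomorphic functions $b_k(s)$ converging uniformly to $p_1(g_s)$. By Hurwitz's theorem there are parameters $s_k\to0$ at which $h^{k_1}(\omega_1)=b_k$. There $\omega_1$ is periodic.

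Follow this attracting cycle as $s$ moves along the segment from $s_k$ to $0$. It stays in the filled Julia set, and all cycles of $h_f$ are repelling, so at some point it becomes indifferent. Its multiplier is a non-constant holomorphic function on the normalization of the curve of periodic points, hence an open map. So there is a map $f'=g_s$, as close to $f$ as we like, with a periodic point $\alpha$ whose multiplier is a root of unity of order divisible by $10$. The cycle of $\alpha$ attracts $\omega_1$, so $f'\in X$.

No critical orbit of $f'$ meets $\alpha$. Hence all iterated preimages of $\alpha$ continue holomorphically. As above we find preimages $b_{j,k}(g)$ of $\alpha(g)$ which converge to $p_j(g)$ as $k\to\infty$, uniformly near $f'$. By Lemma~\ref{lem-finite} and Hurwitz's theorem in several variables, the system
\[
\mu(g)=\mu(f'),\qquad h_g^{k_j}(\omega_j)=b_{j,k}(g)\quad(2\le j\le d-1)
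\]
has solutions tending to $f'$ as $k\to\infty$. They are anchored.
\end{proof}

\section{Parabolic implosion}
\label{sec-implosion}

\emph{Until the end of Section~\ref{sec-fill} we fix an anchored map $f_*$.} Its parabolic point $\alpha$ has period $m$ and multiplier $\mu_*$ of order $q$. For $g$ near $f_*$, let $\alpha(g)$ and $\mu(g)$ be their continuations. Let $K(g)$ be the fiber of $K(h_g)$ that contains $\alpha(g)$, and put
\[
R_g=h_g^{mq},\qquad \mu(g)=\mu_*e^{2\pi i\tau(g)/q^2},\qquad \cP=\{g;\ \tau(g)=0\},
\]
where $\tau$ is holomorphic and vanishes at $f_*$.

\subsection{Fatou coordinates}
Only one critical orbit of $f_*$ is infinite, so there are exactly $q$ attracting petals at $\alpha$. Remove the non-resonant terms of $h_g^m$ up to order $3q$, and rescale. We obtain a local coordinate $z$ centered at $\alpha(g)$ and holomorphic in $g$, such that $R_g$ acts on $Z=z^{-q}$ by
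\begin{equation}
\label{eq-normal}
Z'=e^{-2\pi i\tau}\Bigl(Z+1+\frac{\kappa}{Z}+O(|Z|^{-2})\Bigr),\qquad \kappa=\kappa(g).
\end{equation}
We identify points near $\alpha(g)$ with their coordinate $z$. For a large $M_0$, let $\Pi$ be the component of $\{\re Z>M_0\}$ around the direction $\arg z=0$. Let $\Pi^-$ be the component of $\{\re Z<-M_0\}$ around the direction $\arg z=\pi/q$. Every $f\in\cP$ near $f_*$ has Fatou coordinates on $\Pi$ and $\Pi^-$,
\begin{align*}
\Phi_f&=Z-\kappa\Log Z+O(1/|\re Z|),\\
\Phi_f^-&=Z-\kappa\Log(-Z)-i\pi\kappa+O(1/|\re Z|).
\end{align*}
They conjugate $R_f$ to translation by $1$ and depend holomorphically on $f$. The inverse $\Psi_f$ of $\Phi_f^-$ is defined and univalent on a fixed sector
\[
\Sigma=\{w;\ \re w<-M_1-|\im w|\}.
\]

For an integer $n$ and a map $g\notin\cP$, define the \emph{phase} $\sigma_n(g)=n-1/\tau(g)$. The next statement is Lavaurs' theorem \cite{La} (see also \cite{Sh}). We include a proof, since we need it with $q$ petals and with this normalization.

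\begin{prop}
\label{prop-lavaurs}
Suppose that $g_n\to f\in\cP$, that $\sigma_n(g_n)\to\sigma\in\C$ and that $x_n\to x\in\Pi$, as $n\to\infty$ along some sequence of integers. Let $k$ be an integer such that $w=\Phi_f(x)+\sigma-k\in\Sigma$. Then $R_{g_n}^{n-k}(x_n)$ is defined for large $n$ and converges to $\Psi_f(w)$.
\end{prop}

\begin{proof}
Write $\tau$ and $\kappa$ for $\tau(g_n)$ and $\kappa(g_n)$. Put $\epsilon=e^{2\pi i\tau}-1$ and
\[
\xi=1-\epsilon Z=e^{-2\pi i\tau t},\qquad E=t-\kappa\log\frac{Z}{\xi}-\kappa\Bigl(\frac1\xi-1\Bigr).
\]
Let $\varrho(t)=\min(|t|,|t-1/\tau|)$. Let $\Omega$ be the rhombus of points $t$ whose distance to the segment $[0,1/\tau]$ is at most $\varrho(t)/2$. We have
\[
Z=e^{-\pi i\tau(t+1)}\,\frac{\sin\pi\tau t}{\sin\pi\tau}.
\]
Hence on $\Omega$ we have $|\xi|\asymp1$ and $|Z|\asymp\varrho(t)$. Moreover, the branch of $\log(Z/\xi)$ which is principal near $t=0$ has bounded imaginary part. So
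\begin{equation}
\label{eq-Et}
|E-t|\le C\log\varrho(t)\qquad\text{if }t\in\Omega\text{ and }\varrho(t)\ge2 .
\end{equation}
By \eqref{eq-normal}, $\xi'=e^{-2\pi i\tau}\bigl(\xi-\epsilon\kappa/Z+O(|\epsilon||Z|^{-2})\bigr)$. Up to errors $O(|Z|^{-2}+n^{-1}|Z|^{-1})$, one iterate therefore increases
\[
t\ \text{ by }\ 1+\frac{\kappa}{Z\xi},\qquad \log\frac Z\xi\ \text{ by }\ \frac1Z,\qquad \frac1\xi\ \text{ by }\ \frac\epsilon\xi .
\]
Since $1/(Z\xi)=1/Z+\epsilon/\xi$, we get
\begin{equation}
\label{eq-step}
E'=E+1+O(|Z|^{-2}+n^{-1}|Z|^{-1}).
\end{equation}

Fix a large $M$. Replace $x_n$ by a fixed iterate and increase $k$, so that $\re\Phi_f(x)\in[M,M+1)$ and $\re w\in[-M-1,-M)$. This does not change the imaginary parts of $\Phi_f(x)$ and $w$. It suffices to prove that $R_{g_n}^{n-k}(x_n)$ lies in $\Pi^-$ and has $\Phi_f^-$-coordinate $w+O(1/M)+o(1)$. Indeed, the finitely many remaining iterates converge to those of $R_f$, and $M$ is arbitrary.

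Let $Z_j,t_j,E_j$ be the values along the orbit of $x_n$. Then $E_0=\Phi_f(x)+O(1/M)+o(1)$. For $0\le j\le n-k$, the point $s_j=E_0+j$ is at bounded distance from $[0,1/\tau]$, and $\varrho(s_j)\ge M/2$. We claim that
\[
|t_j-s_j|\le\varrho(s_j)/10 .
\]
For $j=0$ this follows from \eqref{eq-Et}. Suppose that it holds up to $j$. Then $|Z_i|\asymp\varrho(s_i)$ for $i\le j$, and summing \eqref{eq-step} gives
\begin{equation}
\label{eq-sum}
E_{j+1}=s_{j+1}+O\bigl(1/M+(\log n)/n\bigr).
\end{equation}
Also $|t_{j+1}-t_j|\le2$, so $t_{j+1}\in\Omega$ and $\varrho(t_{j+1})\asymp\varrho(s_{j+1})$. Now \eqref{eq-Et} and \eqref{eq-sum} give the claim for $j+1$.

At $j=n-k$, the difference $t_j-1/\tau$ stays bounded as $n\to\infty$. Thus $\xi\to1$ and $Z_j=t_j-1/\tau+o(1)$. Along the orbit $\arg Z$ has gone from about $0$ to about $-\pi$, and $\arg(Z/\xi)$ from about $0$ to about $\pi$. So the endpoint lies in $\Pi^-$, and
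\[
E_j-1/\tau=Z_j-\kappa\Log(-Z_j)-i\pi\kappa+o(1).
\]
By \eqref{eq-sum} the left side is $w+O(1/M)+o(1)$, as required.
\end{proof}

\subsection{The filled Julia set in the repelling coordinate}
For $f\in\cP$, let $\cK_f\subset\C$ be the $1$-periodic set which agrees on $\Sigma$ with $\Psi_f^{-1}(K(f))$. Define $\cB_f\subset\cK_f$ in the same way from the basin of the parabolic cycle. The set $\{(f,w);\ w\in\cK_f\}$ is closed. The set $\{(f,w);\ w\in\cB_f\}$ is open, since the petal $\Pi$ does not depend on $f$. By Proposition~\ref{prop-lavaurs} and in its notation,
\begin{equation}
\label{eq-limit}
x_n\in K(g_n)\text{ for all }n\quad\Longrightarrow\quad \Phi_f(x)+\sigma\in\cK_f .
\end{equation}

Write $\cK$ and $\cB$ for $\cK_{f_*}$ and $\cB_{f_*}$, and $\langle\cdot,\cdot\rangle$ for the Euclidean inner product on $\C$.

\begin{lem}
\label{lem-geometry}
The set $\cB$ is dense in $\cK$, and there is a point $a\in\cK$ with the following properties.
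\begin{enumerate}
\item There are $Q$ arcs, with $10\mid Q$, which end at $a$, are otherwise disjoint from $\cK$, and are tangent at $a$ to $Q$ equally spaced half-lines. Every closed sector at $a$ which avoids these half-lines is contained, near $a$, in $\cB\cup\{a\}$.
\item For every unit vector $\nu$ there is a compact set $A\subset\cK$ containing $a$, such that $A\setminus\{a\}$ is relatively open in $\cK$ and $\max_{x\in A}\langle x-a,\nu\rangle>0$.
\item There are univalent maps $\phi_k$ on the disks $D(0,k)$, which pull $\cK$ back to $\cK$ and $\cB$ back to $\cB$, such that $c_k=\phi_k'(0)\to0$ and
\[
\phi_k(\xi)=\phi_k(0)+c_k(\xi+o(1))\qquad(k\to\infty)
\]
uniformly for $\xi$ in bounded sets.
\end{enumerate}
\end{lem}

\begin{proof}
Write $K=K(f_*)$ and $\Psi=\Psi_{f_*}$. The first return of $h_{f_*}$ to the fiber of $\alpha$ is hybrid equivalent to a polynomial with connected Julia set, whose critical points are preperiodic or attracted by the parabolic cycle. We use the following classical facts about such polynomials \cite{DH1,Mi1}. The set $K$ is locally connected. Its interior is the parabolic basin, which is dense in $K$. Each component of the interior is a Jordan domain, and the iterated preimages of $\alpha$ are dense in its boundary. An external ray lands at $\alpha$ through each repelling petal. Being periodic, its tail is tangent to the repelling direction.

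Let $B$ be a component of the basin which meets $\Psi(\Sigma)$. The connected set $\Psi(\Sigma)$ also meets the complement of $K$, so it meets $\partial B$. For $b\in\partial B$, call a component of $K\setminus\{b\}$ a \emph{branch} if it does not contain $B$. Branches are relatively open, and distinct branches are disjoint. Their diameters form a null family. Otherwise there would be points $x_j$ in distinct branches, at a definite distance from their base points, which converge to some $x\in K$. A small connected neighborhood of $x$ in $K$ would contain two of the $x_j$ and neither base point, which is impossible. Consequently there is an iterated preimage $b\in\partial B\cap\Psi(\Sigma)$ of $\alpha$ all of whose branches are compactly contained in $\Psi(\Sigma)$. Put $a=\Psi^{-1}(b)$. Let $h_{f_*}^j(b)=\alpha$, and let $e$ be the local degree of $\psi=h_{f_*}^j\circ\Psi$ at $a$.

(i) Pull back the tails of the $q$ rays by $\psi$. This gives $Q=qe$ arcs. The statement about sectors follows from the flower theorem.

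(ii) The $Q$ sectors between the arcs are separated by rays, so their bisectors, near $a$, correspond to distinct components of $K\setminus\{b\}$. At least two bisectors make an acute angle with $\nu$. One of these two corresponds to a branch. Let $A$ be the preimage of its closure under $\Psi$.

(iii) For a large integer $N_k$, the map $\xi\mapsto\Psi(\xi-N_k)$ sends $D(0,k)$ univalently into a small sector at $\alpha$. Let $\phi_k$ be its composition with an inverse branch of $\psi$ near $a$. The images are uniformly bounded, so $c_k\to0$. The last assertion is Koebe's distortion theorem.
\end{proof}

\section{Construction of a trap}
\label{sec-trap}

After implosion, two critical orbits reappear at points $w,w'$ of the repelling coordinate. The difference $w'-w$ depends continuously on the map, and both points must lie in $\cK_f$ if the map is to be in $X$. We now find three isolated pieces of $\cK_f\times\cK_f$ which together confine this difference.

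\begin{prop}
\label{prop-trap}
There exist an open triangle $\Theta$ with closed sides $\Gamma_1,\Gamma_2,\Gamma_3$, a point $\theta_0\in\Theta$, and open sets $U_i,V_i\Subset\Sigma$, such that the following hold for $i=1,2,3$ and for all $f\in\cP$ close to $f_*$.
\begin{enumerate}
\item If $w\in\overline{U_i}\cap\cK_f$, $w'\in\overline{V_i}\cap\cK_f$ and $w'-w\in\overline\Theta$, then
\[
w\in U_i,\qquad w'\in V_i,\qquad w'-w\notin\Gamma_i .
\]
\item There is a point $w\in U_i\cap\partial\cK_f$ such that $w+\theta_0\in V_i\cap\partial\cK_f$.
\end{enumerate}
\end{prop}

We place $w$ in a tiny copy $\phi_k$ of the periodic set $\cK$, and $w'$ near $a$. At that scale the arcs of Lemma~\ref{lem-geometry}~(i) are straight. We then arrange that three of them cut off the tips of three branches.

\begin{proof}
\emph{Step 1: three directions.} Pass to a subsequence so that $c_k/|c_k|\to c$. Move the half-lines of Lemma~\ref{lem-geometry}~(i) to the origin and divide them by $c$. Since $10\mid Q$, the open upper half-plane contains four of them which are spaced by $36^\circ$. Write these as $\{\re z=s_j\im z,\ \im z>0\}$. Numbered in order, they satisfy
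\[
\frac{(s_1-s_3)(s_2-s_4)}{(s_1-s_4)(s_2-s_3)}=\frac{\sin^272^\circ}{\sin108^\circ\sin36^\circ}=\frac{1+\sqrt5}{2}.
\]
This is irrational. So, after exchanging the last two half-lines if necessary, the first three, $\ell_1,\ell_2,\ell_3$, satisfy
\begin{equation}
\label{eq-irr}
\frac{s_3-s_1}{s_2-s_1}\notin\mathbb{Q}.
\end{equation}
Choose unit normals $\nu_i$ to $\ell_i$ such that some combination of them with positive coefficients vanishes. Then
\[
\Theta_1=\{y;\ \langle y,\nu_i\rangle>-1\text{ for }i=1,2,3\}
\]
is a triangle containing $0$. Choose $r$ with $\Theta_1\subset D(0,r)$. Let $C_i$ be the open sector between $\ell_i$ and the next of the $Q$ half-lines on the side of $\nu_i$.

\smallskip
\emph{Step 2: three tips.} Let $A_i$ be given by Lemma~\ref{lem-geometry}~(ii) for $\nu_i$, and put
\[
\eta_i=\max_{x\in A_i}\langle x-a,\nu_i\rangle,\qquad \delta=\frac{\min\eta_i}{r+2},\qquad \rho=2+r\delta+\max\diam A_i .
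\]
The points $x\in\cB\cap A_i\setminus\{a\}$ with $\langle x-a,\nu_i\rangle>\eta_i-\delta/2$ form a non-empty open set $G_i\subset\C$.

We look for a point $\vartheta_0$ with large imaginary part, integers $m_i$ and points $x_i\in G_i$ such that $x_i+m_i+\vartheta_0\in\ell_i$ for $i=1,2,3$. This requires each of the three numbers $s_i\im\vartheta_0-\re\vartheta_0$ to lie in a prescribed open subset of $\mathbb{R}/\mathbb{Z}$. By \eqref{eq-irr} and Kronecker's theorem, there are solutions with $\im\vartheta_0$ arbitrarily large. We take it so large that the disk $D(x_i+m_i+\vartheta_0,2\rho)$ avoids $0$, and that $C_i$ coincides in this disk with the half-plane $\{\langle\cdot,\nu_i\rangle>0\}$.

Since $\cK$ and $\cB$ are periodic, we may replace $A_i$ and $x_i$ by their translates by $m_i$. Put $a_i=a+m_i$. For $\xi\in A_i$ and $y\in\delta\overline{\Theta_1}$, we have
\[
\langle\xi+\vartheta_0+y,\nu_i\rangle=\langle\xi-x_i,\nu_i\rangle+\langle y,\nu_i\rangle .
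\]
The first term on the right is always less than $\delta/2$, and is less than $-\eta_i+\delta/2$ for $\xi=a_i$. Therefore
\begin{equation}
\label{eq-out}
\langle\xi+\vartheta_0+y,\nu_i\rangle<-\delta/2\qquad\text{if }\xi=a_i\text{ or }\langle y,\nu_i\rangle=-\delta .
\end{equation}
Let $U_i'$ be the open set of points $\xi$ with $\dist(\xi,A_i)<\min\bigl(1,\tfrac12\dist(\xi,\cK\setminus A_i)\bigr)$. It contains $A_i\setminus\{a_i\}$, and $\overline{U_i'}\cap\cK=A_i$.

\smallskip
\emph{Step 3: proof of} (i). Let $V_i$ be a small Jordan domain which, near $a$, is the region between the two arcs tangent to the sides of $a+cC_i$. For a large $k$ put
\[
U_i=\phi_k(U_i'),\qquad \theta_0=a-\phi_k(0)+c_k\vartheta_0,\qquad \Theta=\theta_0+c_k\delta\,\Theta_1 .
\]
Let $\Gamma_i$ be the side of $\Theta$ which corresponds to $\langle y,\nu_i\rangle=-\delta$. Uniformly for bounded $\xi$ and $y$, as $k\to\infty$,
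\begin{equation}
\label{eq-rescale}
\phi_k(\xi)+\theta_0+c_ky=a+c_k\bigl(\xi+\vartheta_0+y+o(1)\bigr).
\end{equation}
Under the rescaling on the right, every compact subset of $C_i$ is eventually sent into $V_i\cap\cB$. Every compact set disjoint from $\overline{C_i}$ is eventually sent outside $\overline{V_i}$.

Let $w,w'$ be as in (i), with $f=f_*$. Then $w=\phi_k(\xi)$ with $\xi\in A_i$, and $w'-w=\theta_0+c_ky$ with $y\in\delta\overline{\Theta_1}$. By \eqref{eq-rescale}, $w'$ is close to $a$ and different from $a$. Near $a$ the boundary of $V_i$ meets $\cK$ only at $a$, so $w'\in V_i$. By \eqref{eq-out} and \eqref{eq-rescale}, this rules out both $\xi=a_i$ and $w'-w\in\Gamma_i$. Hence (i) holds for $f_*$ when $k$ is large. The pairs $(w,w')$ that would violate (i) form a compact set disjoint from $\cK\times\cK$. By upper semicontinuity of $\cK_f$, (i) also holds for $f$ close to $f_*$.

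\smallskip
\emph{Step 4: proof of} (ii). Let $e_i$ be the unit vector along $\ell_i$. For a small $t_0>0$, consider the rectangle
\[
P_i=\{x_i+se_i+t\nu_i;\ 0\le s\le\rho,\ |t|\le t_0\}.
\]
Its side $s=0$ lies in $\cB\cap U_i'$, and its side $s=\rho$ lies outside $\overline{U_i'}$. After translation by $\vartheta_0$, its side $t=t_0$ lies in $C_i$, and its side $t=-t_0$ lies outside $\overline{C_i}$. Fix $k$ so large that, by \eqref{eq-rescale}, the map $\phi_k+\theta_0$ sends the last two sides into $V_i\cap\cB$ and outside $\overline{V_i}$, respectively.

For $f$ close to $f_*$, put $W=\cK_f\cap\overline{U_i}$ and $W'=(\cK_f\cap\overline{V_i})-\theta_0$. A given compact subset of $\cB$ lies in $\cB_f$ if $f$ is close enough. So the quadrilateral $\phi_k(P_i)$ has one side in the interior of $W$ and the opposite side outside $W$. The other two sides are placed in the same way with respect to $W'$. Apply the Poincar\'e--Miranda theorem to the signed distance functions of $W$ and $W'$. We obtain a point $w\in\partial W\cap\partial W'$. By (i), $w\in U_i$ and $w+\theta_0\in V_i$, so both points lie in $\partial\cK_f$.

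Finally, translate all the $U_i$ and $V_i$ by one negative integer, so that they are compactly contained in $\Sigma$.
\end{proof}

\section{Misiurewicz maps in the trap}
\label{sec-fill}

The purpose of this section is to realize the three pairs of Proposition~\ref{prop-trap}~(ii) by sequences of maps in $X$ with a common limit.

Let $\omega_1$ be the critical point of $f_*$ with infinite orbit. Choose $k_1$ with $h_{f_*}^{k_1}(\omega_1)\in\Pi$. For $j\ge2$ choose $k_j$ with $h_{f_*}^{k_j}(\omega_j)=\alpha$, taking the same $k_j$ for coinciding critical points. For $g$ near $f_*$, let $u_j(g)$ be the $z$-coordinate of $h_g^{k_j}(\omega_j)$. The point $u_1(g)\in\Pi$ and the set $\{u_2(g),\dots,u_{d-1}(g)\}$ do not depend on the labeling, and they vary continuously with $g\in\Lambda$. By Lemma~\ref{lem-finite}, the map
\[
F=(\mu,u_2,\dots,u_{d-1})
\]
is a finite branched covering from a neighborhood of the labeled map $f_*$ onto a neighborhood of $(\mu_*,0,\dots,0)$.

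\begin{prop}
\label{prop-fill}
For every large integer $L$ there is a map $f_L\in\cP$ such that $f_L\to f_*$ as $L\to\infty$, such that $u_2=\dots=u_{d-1}\in\Pi$ and
\[
\Phi_{f_L}(u_2)-\Phi_{f_L}(u_1)=L+\theta_0 ,
\]
and with the following property. For each $i\in\{1,2,3\}$ there are Misiurewicz maps $g_n\in X$, indexed by an infinite set of integers $n$, such that $g_n\to f_L$ and $\sigma_n(g_n)\to\sigma$, where
\[
\Phi_{f_L}(u_1)+\sigma\in U_i,\qquad \Phi_{f_L}(u_1)+\sigma+\theta_0\in V_i .
\]
In particular $f_L$ and $f_*$ belong to $S(X)$.
\end{prop}

\begin{proof}
\emph{A family with two parameters.} On the surface $\{u_2=\dots=u_{d-1}\}$, write $u$ for the common value. Then $(\mu,u)$ is a finite branched covering of a bidisk. If the bidisk is small, the components of the discriminant other than $\{\mu=\mu_*\}$ meet this line at most at $u=0$. Let
\[
D_L=\{u\in\Pi;\ |u^{-q}-L|<L/2\}.
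\]
For large $L$ and small $r_L>0$, the covering is unbranched over $\{0<|\mu-\mu_*|<r_L\}\times D_L$. After a substitution $\mu=\mu_*+y^e$ it has a holomorphic section, which is bounded and so extends across $y=0$. We obtain a holomorphic family $g_{y,u}$, for $y$ near $0$ and $u\in D_L$, with
\[
F(g_{y,u})=(\mu_*+y^e,u,\dots,u).
\]
The maps $f=g_{0,u}$ lie in $\cP$ and tend to $f_*$ uniformly as $L\to\infty$. The function
\[
\theta=\Phi_f(u)-\Phi_f(u_1)=u^{-q}+O(\log L)
\]
is holomorphic on $D_L$. By Rouch\'e's theorem we may use $\theta\in D(L,L/4)$ as a parameter in place of $u$. Write $g_{y,\theta}$ for the resulting family and $f^\theta=g_{0,\theta}$. Define $f_L=f^{L+\theta_0}$.

\smallskip
\emph{Preimages of $\alpha$ move slowly.} All critical points of $f^\theta$ lie in the parabolic basin, so no critical orbit meets $\alpha$. Hence each iterated preimage $p$ of $\alpha$ moves holomorphically over $D(L,L/4)$. It is bounded independently of $p$ and $L$. The same is true of $\Psi_{f^\theta}(w)$, viewed as a point of the dynamical plane. By Cauchy's estimate, both have derivative $O(1/L)$ in $\theta$ on the disk $\Delta=D(L+\theta_0,1)$.

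Suppose that $p$ lies in $\Psi_{f_L}(U_i\cup V_i)$ at the center of $\Delta$. Near $\overline{U_i}\cup\overline{V_i}$, the derivative of $\Psi_{f^\theta}$ in $w$ is bounded away from $0$. It follows that
\[
w_p(\theta)=\Psi_{f^\theta}^{-1}(p(\theta))
\]
is defined on $\Delta$ and satisfies $|w_p'|\le1/4$, once $L$ is large. The bound on $L$ does not depend on $p$.

\smallskip
\emph{Solving the critical relations.} Fix $i$, and let $w$ be given by Proposition~\ref{prop-trap}~(ii) for $f_L$. Let $\eta>0$ be small. Iterated preimages of $\alpha$ are dense in $\partial K(f_L)$. So there are two of them, $p$ and $p'$, such that at $\theta=L+\theta_0$ we have $|w_p-w|<\eta$ and $|w_{p'}-w-\theta_0|<\eta$. By the contraction principle, the equation
\[
\theta-L=w_{p'}(\theta)-w_p(\theta)
\]
has a unique solution $\theta_\eta\in\Delta$, and $|\theta_\eta-L-\theta_0|\le4\eta$. Put $\sigma_\eta=w_p(\theta_\eta)-\Phi_{f^{\theta_\eta}}(u_1)$. Then $(\sigma_\eta,\theta_\eta)$ is an isolated solution of
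\begin{equation}
\label{eq-system}
\Psi_{f^\theta}\bigl(\Phi_{f^\theta}(u_1)+\sigma\bigr)=p(\theta),\qquad
\Psi_{f^\theta}\bigl(\Phi_{f^\theta}(u)+\sigma-L\bigr)=p'(\theta).
\end{equation}

For large $n$, choose $y=y_n(\sigma)$ holomorphically near $\sigma_\eta$ so that $g=g_{y,\theta}$ has phase $\sigma_n(g)=\sigma$. The points $p$ and $p'$ continue to preimages of $\alpha(g)$. By Proposition~\ref{prop-lavaurs}, the two sides of each of the equations
\[
R_g^{\,n}(u_1)=p(g),\qquad R_g^{\,n-L}(u)=p'(g)
\]
converge to those of \eqref{eq-system}, uniformly near $(\sigma_\eta,\theta_\eta)$. By Hurwitz's theorem these equations have solutions which tend to $(\sigma_\eta,\theta_\eta)$. At such a solution every critical point is eventually mapped to $\alpha(g)$ by $h_g$, so $g\in X$. Since $\mu(g)\neq0$, no critical point is periodic, so $g$ is Misiurewicz.

Now let $\eta\to0$ and take a diagonal sequence. It converges to $f_L$, and its phases converge to $w-\Phi_{f_L}(u_1)$.
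\end{proof}

\section{Rigidity and homotopy type}
\label{sec-proofs}

We now show that a homotopy cannot take $f_L$ out of the trap, and deduce the theorems.

\subsection{Proof of Theorem~\ref{thm-rigid}}
By Propositions~\ref{prop-dense} and~\ref{prop-fill}, the anchored maps form a dense subset of $S(X)$. So it suffices to prove that $H(f_*,t)=f_*$ for every anchored map $f_*\in N$ and every $t$.

Choose an open ball $\cN\subset\Lambda$ around $f_*$, so small that all the previous constructions are valid on a neighborhood of $\overline\cN$, and that $f_*$ is the only map in $\cP\cap\overline\cN$ with $u_2=\dots=u_{d-1}=0$. By Tietze's theorem, extend $(f,x)\mapsto\Phi_f(x)$ continuously to all maps $g$ in this neighborhood and all $x\in\Pi$. Fix a large $L$. When all $u_j(g)$ lie in $\Pi$, consider the finite set
\[
\cD(g)=\{\Phi_g(u_j)-\Phi_g(u_1)-L;\ 2\le j\le d-1\}.
\]
It depends continuously on $g$. Let $\cZ_L$ be the set of $f\in\cP\cap\overline\cN$ such that $\cD(f)$ is defined and contained in $\overline\Theta$. For these maps $u_j^{-q}=L+O(\log L)$ when $j\ge2$. Hence $\cZ_L$ shrinks to $f_*$ as $L\to\infty$. In particular $\cZ_L\subset\cN$ for large $L$, and the points $u_j(f)$, for $f\in\cZ_L$ and $j\ge2$, lie in an open set $\Pi_L\Subset\Pi$. Define the open set
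\[
\cO=\{g\in\cN;\ u_j(g)\in\Pi_L\text{ for all }j\ge2,\ \cD(g)\subset\Theta\}.
\]
It contains $f_L$, which lies in $N$ for large $L$. Put $f_t=H(f_L,t)$. Let $t_1$ be the first time at which $f_t\notin\cO$, and let $t_1=1$ if there is none.

\begin{claim*}
For all $t\le t_1$ and $i=1,2,3$, we have $f_t\in\cP$ and $\cD(f_t)\cap\Gamma_i=\emptyset$.
\end{claim*}

Fix $i$, and let $g_n\to f_L$ be the sequence of Proposition~\ref{prop-fill}. It lies in $N$ for large $n$. The paths $g_{n,t}=H(g_n,t)$ converge uniformly to the path $f_t$. So $\cD(g_{n,t})$ is defined for all $t\le t_1$ when $n$ is large. Say that $(n,t)$ is \emph{confined} if $g_{n,t}\notin\cP$ and the point
\[
w_{n,t}=\Phi_{g_{n,t}}(u_1)+\sigma_n(g_{n,t})
\]
satisfies
\[
w_{n,t}\in U_i,\qquad w_{n,t}+\cD(g_{n,t})\subset V_i .
\]
Say that $(n,t)$ is \emph{weakly confined} if the same holds with $\overline{U_i}$ and $\overline{V_i}$. For fixed $n$ the first condition is open in $t$. The second is closed, because a bound on $\sigma_n$ keeps $\tau$ away from $0$. By Proposition~\ref{prop-fill}, $(n,0)$ is confined for large $n$.

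Consider any sequence of weakly confined pairs $(n,s_n)$ with $n\to\infty$ and $s_n\le t_1$. Pass to a subsequence so that $s_n\to t$ and $w_{n,s_n}\to w$. The phases are bounded, so $f_t\in\cP$. The maps $g_{n,s_n}$ lie in $X$, so their points $u_j$ lie in their filled Julia sets. By \eqref{eq-limit} and the periodicity of $\cK_{f_t}$,
\[
w\in\overline{U_i}\cap\cK_{f_t},\qquad w+\cD(f_t)\subset\overline{V_i}\cap\cK_{f_t}.
\]
Also $\cD(f_t)\subset\overline\Theta$, since $t\le t_1$. Proposition~\ref{prop-trap}~(i) now gives
\begin{equation}
\label{eq-strict}
w\in U_i,\qquad w+\cD(f_t)\subset V_i,\qquad \cD(f_t)\cap\Gamma_i=\emptyset .
\end{equation}
In particular, the pairs of the subsequence are eventually confined.

Suppose that for infinitely many $n$ there is a first time $s_n\le t_1$ at which $(n,s_n)$ is not confined. These pairs are weakly confined, which contradicts what we have just proved. Therefore, for large $n$, the pair $(n,t)$ is confined for all $t\le t_1$. Applying the previous paragraph to the constant sequence $s_n=t$, we get $f_t\in\cP$ and \eqref{eq-strict}. This proves the claim.

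\smallskip
By the claim, for $t\le t_1$ we have $f_t\in\cZ_L$ and $\cD(f_t)\subset\Theta$. So $f_t\in\cO$, also at $t=t_1$. Thus the path never leaves $\cO$, and $H(f_L,t)\in\cZ_L$ for all $t\in[0,1]$. As $L\to\infty$, both $f_L$ and $\cZ_L$ converge to $f_*$. By continuity, $H(f_*,t)=f_*$. \qed

\subsection{Proof of Theorem~\ref{thm-contractible}}
We first check that $X$ contains a Misiurewicz map. In $\poly(T)$, take $z^{\delta(v)}$ on every fiber except one periodic fiber, where we take $z^{\delta(v)}+c$. The first return map to the next fiber has the form $z^D+c$. If $0$ is strictly preperiodic for this polynomial, we obtain a Misiurewicz map in $\cC(T)$. Its preimage under straightening, which exists by \cite{SW}, is a Misiurewicz map in $\cC(\lambda_0)$. So $S(X)\neq\emptyset$. Moreover $S(X)$ has no isolated points, because the Misiurewicz maps and the anchored maps are disjoint dense subsets of it.

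(i) By Theorem~\ref{thm-rigid}, a contraction of a neighborhood of a point of $S(X)$ would keep infinitely many points fixed. This is absurd.

(ii) If $\varphi$ has a homotopy inverse $\varphi'$, then $\varphi'\circ\varphi$ is the identity on $S(X)$, by Theorem~\ref{thm-rigid}.

(iii) A map from $\cC(d)$ to a CW complex takes values in a finite subcomplex, so it extends to a neighborhood of $\cC(d)$ in $\C^{d-1}$. Since $\cC(d)$ is cellular \cite{BH,La}, the map is null-homotopic. If it were a homotopy equivalence, $\cC(d)$ would be contractible, contrary to (i). \qed

\end{document}
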